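# The BRST cohomology of the pure spinor superstring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the BRST cohomology of Berkovits's pure spinor superstring at nonzero momentum, at every mass level and in every ghost number. In ghost numbers one and two it is the light-cone Green–Schwarz spectrum. It vanishes in all other ghost numbers except zero, where it is nonzero even off shell. These unwanted classes cancel exactly against the third sheaf cohomology of the pure spinor βγ-system. We compute that sheaf cohomology in all degrees, in terms of the simple affine vertex algebra of $E_6$ at level $-3$.

## 1. Introduction

The Brink–Schwarz superparticle is a toy model for the Green–Schwarz superstring. Getzler and Pohorence [GP] prove that, away from zero momentum, its classical Batalin–Vilkovisky cohomology vanishes below degree $-1$ and is supported on the light cone. They note that the sheaf cohomology which complicates their construction has a counterpart on the punctured cone of pure spinors.

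The question behind the toy model is whether the string itself has a manifestly super-Poincaré covariant quantization with exactly the right states. We prove that the pure spinor formalism [B1] is such a quantization.

### 1.1 The complex

We work over $\mathbb C$. Let $\gamma^m_{\alpha\beta}$ and $\gamma^{m\,\alpha\beta}$ be the symmetric $16\times16$ gamma matrices in ten dimensions, with $\gamma^m\gamma^n+\gamma^n\gamma^m=2\eta^{mn}$. Put
$$X=\{\lambda\in\mathbb C^{16}\setminus 0:\ \lambda\gamma^m\lambda=0\}.$$
The ghost system is the sheaf $\mathcal D$ of chiral differential operators on $X$, glued from systems of eleven free βγ pairs [GMS, N]. It is graded by conformal weight, which we call *energy*, and by *ghost number*. The field $\lambda(z)=\sum\lambda_nz^{-n}$ has energy $0$ and ghost number $1$.

The matter fields are $P^m=\sum P^m_nz^{-n-1}$, $\theta^\alpha=\sum\theta^\alpha_nz^{-n}$ and $p_\alpha=\sum p_{\alpha,n}z^{-n-1}$, with
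$$[P^m_r,P^n_s]=r\eta^{mn}\delta_{r+s,0},\qquad \{p_{\alpha,r},\theta^\beta_s\}=\delta_\alpha^\beta\delta_{r+s,0}.$$
Their Fock space $F_k$ is generated by a vector killed by $p_0$ and all positive modes, on which $P_0=k$. For a module $M$ over $H^0(X,\mathcal D)$, set
$$C(M)=M\otimes F_k,\qquad Q=\oint\lambda^\alpha d_\alpha,$$
$$d_\alpha=p_\alpha+\tfrac12P_m(\gamma^m\theta)_\alpha+\tfrac18(\gamma^m\theta)_\alpha(\theta\gamma_m\partial\theta),$$
where $\oint$ is the residue. Then $Q^2=0$. The operator $Q$ raises the ghost number $g$ by one and preserves the total energy, or mass level, $N$. We do not include $k^2/2$ in $N$.

Let $\mathcal F=\bigoplus_N\mathcal F_N$ be the light-cone Green–Schwarz Fock space of eight bosons and eight periodic fermions, so that
$$\sum_N\dim\mathcal F_N\,x^N=16\prod_{n\ge1}\Big(\frac{1+x^n}{1-x^n}\Big)^8 .$$

### 1.2 Results

**Theorem A.** *Let $k\neq0$, and let $H^g_N$ be the cohomology of $C(H^0(X,\mathcal D))$ in ghost number $g$ and energy $N$.*

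1. *$H^g_N=0$ unless $g\in\{0,1,2\}$.*
2. *If $k^2+2N\neq0$, then $H^1_N=H^2_N=0$. If $k^2+2N=0$, then $H^1_N\cong H^2_N\cong\mathcal F_N$ as $\mathbb Z/2$-graded representations of the transverse $\mathrm{Spin}(8)$, up to overall parity.*
3. *The dimension of $H^0_N$ is independent of $k$, and $\sum_N\dim H^0_N\,x^N=2^{16}(x^2+56x^3+\cdots)$. The full series is (8.2).*

To remove the classes in (3), let $\check C$ be the Čech complex of $\mathcal D$ for the sixteen standard charts of $X$. Let $\tau_{\le3}\check C$ be its canonical truncation, which keeps all cochains of degree less than $3$ and the cocycles of degree $3$.

**Theorem B.** *Let $k\ne0$. Grade the total complex $C(\tau_{\le3}\check C)$ by ghost number plus Čech degree. In energy $N$, its cohomology is $\mathcal F_N$ in degrees $1$ and $2$ if $k^2+2N=0$, and is zero in all other cases.*

Let $V$ be the simple affine vertex algebra of $\mathfrak e_6$ at level $-3$, and let $V^{(j)}$ be its spectral flows, defined in §2.

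**Theorem C.** *There is an isomorphism of vertex algebras $H^0(X,\mathcal D)\cong V$. As $V$-modules,*
$$H^3(X,\mathcal D)\cong H^7(X,\mathcal D)\cong V^{(1)},\qquad H^{10}(X,\mathcal D)\cong V^{(2)}.$$
*All other cohomology groups of $\mathcal D$ vanish.*

We note three consequences.

- For $N>0$ on shell, $H^1_N$ is a module over $\mathrm{Spin}(9)$ and the Clifford algebra of the sixteen supercharges. Such a module is determined by its graded $\mathrm{Spin}(8)$-character. So Theorem A identifies the full massive supermultiplets.
- Each ghost number component of $V$ is irreducible under the Lorentz and ghost number currents [AP, §8]. Hence the traditional state space, generated by these currents and $\lambda$, is the part of $V$ with $g\geq0$. Parts (1) and (2) of Theorem A therefore hold for it too.
- By the Künneth formula, the degree two cohomology of a left-moving and a right-moving copy of the complex in Theorem B is the type II spectrum, with level matching.

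We make no claims about $k=0$ or about amplitudes.

### 1.3 Previous work

Berkovits [B2] derived the Green–Schwarz spectrum in ghost number one by a physical argument, and this answer is generally accepted. The argument replaces $Q$ by an operator with an infinite chain of ghosts, and uses regularized divergent sums and a normalizability prescription. It also uses a parametrization of only part of the cone, whose adequacy for massive states is stated as an expectation [B2, footnote 4].

DDF operators [Mu, J, BJ] produce the Green–Schwarz states as classes of $Q$ itself. That there are no other classes is again stated as an expectation [BJ, §3.3]. The first massive level was solved directly in [BC], and a vertex operator for the second was constructed in [HM].

Aisaka, Arroyo, Berkovits and Nekrasov [AABN] stressed that the space on which $Q$ acts must be specified. They proposed to keep Čech degrees $0$ and $3$, conjectured a correspondence between these two sectors, and checked characters through the fifth mass level. Eager, Lockhart and Sharpe [ELS] argued from characters for an affine $E_6$ symmetry, and mention unpublished work of Movshev on it. Movshev [Mo] studied a different definition of the ghost state space.

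To my knowledge, Theorem A(2) is the first proof of the spectrum at all mass levels for the original operator $Q$. The determination of the other ghost numbers is new. In particular, the off-shell classes in A(3) appear to be new; at $k=0$ the stress tensor was known to be a nontrivial class [BM]. Theorems B and C establish the proposals of [AABN] and [ELS] just described.

### 1.4 Method

A light-cone filtration splits off $\mathcal F$ and leaves a reduced complex on which $\widehat{\mathfrak{so}}_8$ acts at level zero. The main step is to invert a *Lorentz current* in this complex. A quadratic relation in $V$ shows that the localized cohomology lies in a single ghost number. In every other ghost number the cohomology is therefore integrable of level zero, so $\mathfrak{so}_8$ acts trivially on it. Eight supercharges must then act by zero, and this forces the reduced energy to vanish. What remains is the superparticle.

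## 2. The vertex algebra $V$

Let $\mathfrak g=\mathfrak e_6$, with roots of square length $2$. A minuscule coweight $J$ has $(J|J)=4/3$ and defines a grading
$$\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1,\qquad \mathfrak g_0=\mathfrak{so}_{10}\oplus\mathbb CJ .$$
Here $\mathfrak g_1$ is a half-spin representation, whose basis we call $\lambda^\alpha$.

Write $Y(a,z)=\sum a_{(n)}z^{-n-1}$. Let $\omega\in V$ be the Sugawara vector and put $\Delta=\omega_{(1)}$. We give $V$ the conformal vector $T_V=\omega+\partial J$. Thus ghost number is $J_{(0)}$ and energy is $\Delta-J_{(0)}$.

The spectral flow $M^{(j)}$ of a $V$-module $M$ is the same space, with $a_{(n)}$ acting as $a_{(n+jr)}-3j(J|a)\delta_{n,0}$ for $a\in\mathfrak g_r$. It is again a $V$-module. In terms of the original action, its gradings are
$$g=J_{(0)}-4j,\qquad N=\Delta+(j-1)J_{(0)}+2j(2-j).\tag{2.1}$$
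For $j=0,1,2$, the module $V^{(j)}$ has $N\ge0$ and finite-dimensional $(N,g)$-components. The lowest energy space of $V^{(1)}$ is a line with $(N,g)=(2,-4)$.

For a root vector $e$ with $\mathfrak{sl}_2$-triple $(e,h,f)$, let $\mathfrak g^m$ be the $m$-eigenspace of $\operatorname{ad}h$. Then
$$\mathfrak g^2=\mathbb Ce,\qquad \mathfrak g^{\pm1}\cong\Lambda^3\mathbb C^6,\qquad \mathfrak g^0=\mathbb Ch\oplus\mathfrak{sl}_6 ,$$
and the bracket makes $\mathfrak g^1$ symplectic. We use two results of Arakawa and Moreau [AM, §§3–4].

**(F1)** We have $S^2\mathfrak g=\mathbf 1\oplus\mathbf{650}\oplus\mathbf{2430}$, and the map $S^2\mathfrak g\to V$ given by $ab\mapsto\frac12(a_{(-1)}b+b_{(-1)}a)$ kills $\mathbf{650}$. A highest weight vector of $\mathbf{650}$ has the form $ea-w$, with $a$ a root vector of $\mathfrak{sl}_6$ and $w\in S^2\mathfrak g^1$.

Acting by $\mathfrak{sl}_6$ gives the relations
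$$e_{(-1)}a=\phi(a)\quad\text{in }V,\qquad a\in\mathfrak{sl}_6,\tag{2.2}$$
where $\phi:\mathfrak{sl}_6\to S^2\mathfrak g^1$ is equivariant. Since $S^2\mathfrak g^1=\mathbf{35}\oplus\mathbf{175}$, the map $\phi$ is a multiple of the action map $\mathfrak{sl}_6\to\mathfrak{sp}(\mathfrak g^1)\cong S^2\mathfrak g^1$.

**(F2)** The Zhu algebra of $(V,\omega)$ is $\mathbb C\times U(\mathfrak g)/\mathcal J$, where $\mathcal J$ is the Joseph ideal, of infinitesimal character $\rho-\varpi_4$.

On the second factor $\Delta$ acts by $(|\rho-\varpi_4|^2-|\rho|^2)/18=-2$. So the lowest $\Delta$-eigenvalue of a graded $V$-module is $-2$ or $0$. In the second case $\mathfrak g$ acts trivially on the lowest eigenspace.

**Lemma 2.1.** *A $V$-module on which the energy is diagonalizable, with positive integer eigenvalues, is a direct sum of copies of $V^{(1)}$.*

*Proof.* Write the module as $M^{(1)}$. By (2.1), $\Delta\ge-1$ on $M$. By (F2), $\Delta\geq0$, and each vector with $\Delta=0$ is killed by all $a_{(n)}$ with $a\in\mathfrak g$ and $n\ge0$. A nonzero such vector generates a copy of the simple module $V$. The quotient of $M$ by the sum of these copies has $\Delta>0$, so it vanishes by (F2). ∎

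## 3. Proof of Theorem C

We use the following standard facts about chiral differential operators (CDOs) on a smooth variety; see [GMS].

- Isomorphism classes of CDOs, if any exist, form a torsor under $H^1(\Omega^2\to\Omega^3_{\rm cl})$.
- A CDO has a filtration, finite in each energy, whose associated graded is the symmetric algebra on one copy of $T\oplus\Omega^1$ in each energy $1,2,\dots$.
- On a connected affine variety $U$, a CDO is simple. The commutant of $\mathcal O(U)$ consists of the differential polynomials in $\mathcal O(U)$.
- Suppose a Lie algebra $\mathfrak b$ with an invariant form acts on $U$ and trivializes $T_U$. Then the universal vertex algebra generated by $\mathcal O(U)$ and the currents of $\mathfrak b$ is a CDO.

Let $Y=X/\mathbb C^*$ be the ten-dimensional spinor variety, with $K_Y=\mathcal O(-8)$. The bundles $\mathcal O(1)$, $T_Y$ and $\Omega_Y$ have highest weights $(\frac12,\dots,\frac12)$, $(1,1,0,0,0)$ and $(0,0,0,-1,-1)$.

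Bott's theorem takes the following form. Add $(4,3,2,1,0)$ to the highest weight. If two entries have the same absolute value, all cohomology vanishes. Otherwise it lies in one degree, the number of pairs of entries with negative sum. In particular, $H^i(X,\mathcal O)=0$ for $i\ne0,10$.

### 3.1 Localizing $V$

The energy zero part $A$ of $V$ is a quotient of $\mathbb C[\lambda]$. The ten quadrics $\lambda\gamma^m\lambda$ lie in $\mathbf{650}$, because the top $J$-eigenspace of $\mathbf{2430}$ is irreducible under $\mathfrak g_0$. So they vanish in $A$. The coordinate ring of the cone $\overline X$ is irreducible in each degree, and $e_{(-1)}^n\mathbf 1\ne0$ for all $n$ at negative level. Hence $A=\mathbb C[\overline X]$.

A nonnegatively graded vertex algebra localizes to a sheaf of vertex algebras on the spectrum of its degree zero part ([Bo]; see also [ADS, Theorem 3.12]). The sections over $\{a\ne0\}$ are obtained by inverting $a_{(-1)}$. Let $\widetilde V$ be the resulting sheaf on $X$.

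**Proposition 3.1.** $\widetilde V\cong\mathcal D$.

*Proof.* The local statement is a form of the free field realization of [BMR]. Let $e\in\mathfrak g_1$ be a root vector. The chart $U=\{e\ne0\}$ is $\mathbb C^*\times\mathbb C^{10}$, with coordinates $e$ and a basis $y_i$ of $\mathfrak g^1\cap\mathfrak g_1$. The Lie algebra $\mathfrak b=\mathbb Ch\oplus(\mathfrak g^1\cap\mathfrak g_0)$ acts by the vector fields $2e\partial_e+\sum y_i\partial_{y_i}$ and $e\partial_{y_i}$, which trivialize $T_U$.

Let $\mathcal B\subset\widetilde V(U)$ be generated by $\mathcal O(U)$ and $\mathfrak b$. The operator $e_{(-1)}(e^{-1})_{(-1)}$ is unipotent in each energy. Thus $e_{(-1)}$ is bijective on both $\mathcal B$ and $\widetilde V(U)$.

Now $\mathcal B$ contains $e$, $h$ and $\mathfrak g^1$, so it contains $\mathfrak{sl}_6$ by (2.2). Applying $v_{(0)}$ to (2.2), for $v\in\mathfrak g^{-1}$, gives $e_{(-1)}[v,a]\in\mathcal B$. So $\mathcal B$ contains $\mathfrak g^{-1}$, hence all of $\mathfrak g$, and $\mathcal B=\widetilde V(U)$. It is a nonzero quotient of a simple CDO, so it is that CDO.

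It remains to show that $X$ has only one CDO. The classifying group is $\mathbb H^3(X,\Omega^{\ge2})$, and there is an exact sequence
$$\mathbb H^2(X,\mathcal O\to\Omega^1)\to\mathbb H^3(X,\Omega^{\ge2})\to H^3_{\rm dR}(X).$$
The last group vanishes by the Gysin sequence of $X\to Y$. For the first, $H^2(X,\mathcal O)=0$. By Bott's theorem the only possible contribution to $H^1(X,\Omega^1)$ is the line $H^1(Y,\Omega_Y)$. It is spanned by the hyperplane class, which dies on $X$. So the first group vanishes too.

Finally, the isomorphisms $\widetilde V\cong\mathcal D$ form a torsor under the closed two-forms. By reductivity, one of them is $\mathrm{Spin}(10)\times\mathbb C^*$-equivariant. ∎

Thus $V$ embeds in $H^0(X,\mathcal D)$, and all $H^i(X,\mathcal D)$ are $V$-modules.

### 3.2 The cohomology

The modules $H^0(X,\mathcal D)/V$ and $H^i(X,\mathcal D)$, for $0<i<10$, vanish in energy zero. By Lemma 2.1 they are sums of copies of $V^{(1)}$. The multiplicities are the dimensions of their components with $(N,g)=(2,-4)$.

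Push this component of $\mathcal D$ forward to $Y$. It is filtered by bundles $\mathcal E(-4)$, with $\mathcal E$ as in the table below. The last two rows occur exactly once.

| $\mathcal E$ | shifted weights of the summands of $\mathcal E(-4)$ | cohomology |
|---|---|---|
| $\mathcal O$ | $(2,1,0,-1,-2)$ | $0$ |
| $T_Y$ | $(3,2,0,-1,-2)$ | $0$ |
| $\Omega_Y$ | $(2,1,0,-2,-3)$ | $0$ |
| $T_Y\otimes\Omega_Y$ | $(3,2,0,-2,-3)$, $(3,1,0,-1,-3)$, $(2,1,0,-1,-2)$ | $0$ |
| $S^2T_Y$ | $(4,3,0,-1,-2)$, $(3,2,1,0,-2)$ | $H^3=\mathbb C$ |
| $S^2\Omega_Y$ | $(2,1,0,-3,-4)$, $(2,0,-1,-2,-3)$ | $H^7=\mathbb C$ |

This proves Theorem C in degrees below $10$. Degrees above $10$ vanish because $X\to Y$ is affine.

Let $v$ span $H^{10}(Y,\mathcal O(-8))\subset H^{10}(X,\mathcal D)$. It is $\mathfrak{so}_{10}$-invariant and has $(N,g)=(0,-8)$. By Serre duality the components $(0,-7)$ and $(1,-7)$ of $H^{10}(X,\mathcal D)$ vanish, since $\mathcal O(-1)$, $T_Y(-1)$ and $\Omega_Y(-1)$ have no sections.

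So $v$ is killed by $\lambda_{(-1)}$, by $\lambda_{(-2)}$, and by all modes that lower the energy. These are the vacuum conditions of $V^{(2)}$, so $v$ generates a copy of $V^{(2)}$.

The energy zero part of $V^{(2)}$ is the analogue of $A$ for $\mathfrak g_{-1}$. By Serre duality it has the same graded dimension as $H^{10}(X,\mathcal O)$. The quotient $H^{10}(X,\mathcal D)/V^{(2)}$ therefore has positive energies and no $(2,-4)$-component. It vanishes by Lemma 2.1. ∎

## 4. The stress tensor as a supersymmetry variation

Put
$$\Pi_m=P_m+\tfrac12\theta\gamma_m\partial\theta,\qquad q_\alpha=\oint\Big(p_\alpha-\tfrac12P_m(\gamma^m\theta)_\alpha-\tfrac1{24}(\gamma^m\theta)_\alpha(\theta\gamma_m\partial\theta)\Big),$$
$$T=T_V+\tfrac12P^2+\partial\theta^\alpha p_\alpha=T_V+\tfrac12\Pi^2+\partial\theta^\alpha d_\alpha .$$
Both $Q$ and $q_\alpha$ are odd derivations of the vertex algebra $V\otimes F_0$. Siegel's free field operator products [S] give
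$$Q\theta=\lambda,\quad Q\Pi_m=\lambda\gamma_m\partial\theta,\quad Qd=\Pi_m\gamma^m\lambda,\quad QT=0,\quad q_\alpha\theta^\beta=\delta_\alpha^\beta .$$
They also show that $q_\alpha$ kills $\Pi$, $d$ and $T$. On $C(M)$,
$$\{Q,q_\alpha\}=0,\qquad\{q_\alpha,q_\beta\}=-k_m\gamma^m_{\alpha\beta},\qquad T_{(1)}=\tfrac12k^2+N.$$

Define $B^\alpha{}_\beta\in\mathfrak g_0$ by
$$[B^\alpha{}_\beta,\lambda^\gamma]=\lambda^\alpha\delta^\gamma_\beta-\tfrac12\gamma^{m\,\alpha\gamma}(\gamma_m\lambda)_\beta .$$
This transformation lies in $\mathfrak g_0$ by the Fierz identity
$$(\gamma^{mn})^\alpha{}_\beta(\gamma_{mn})^\gamma{}_\delta=4\gamma^{m\,\alpha\gamma}\gamma_{m\,\beta\delta}-2\delta^\alpha_\beta\delta^\gamma_\delta-8\delta^\alpha_\delta\delta^\gamma_\beta .$$

The next lemma is a form of Berkovits's identity $QG^\alpha=\lambda^\alpha T$ [B3]. We include a proof in order to control normal ordering.

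**Lemma 4.1.** *For a suitable constant $c$, the vector*
$$\Xi^\alpha=\theta^\alpha_{(-1)}T-\tfrac12\Pi_{m(-1)}(\gamma^md)^\alpha-B^\alpha{}_\beta\,\partial\theta^\beta+c\,\partial^2\theta^\alpha$$
*satisfies $Q\Xi^\alpha=0$ and $q_\beta\Xi^\alpha=\delta^\alpha_\beta T$.*

*Proof.* The second identity is immediate. For the first, work modulo multiples of $\partial^2\lambda^\alpha=Q\partial^2\theta^\alpha$. Reordering the factors in a term $\lambda\,\partial\theta\,d$ produces only such multiples. Since $Qa=-[a,\lambda^\gamma]d_\gamma$ for $a\in\mathfrak g_0$, we find
$$Q\big(\tfrac12\Pi_m(\gamma^md)^\alpha\big)\equiv\tfrac12\lambda^\alpha\Pi^2+\tfrac12(\lambda\gamma_m\partial\theta)(\gamma^md)^\alpha,$$
$$Q(B^\alpha{}_\beta\partial\theta^\beta)\equiv B^\alpha{}_{\beta(-1)}\partial\lambda^\beta+\lambda^\alpha\partial\theta^\beta d_\beta-\tfrac12(\lambda\gamma_m\partial\theta)(\gamma^md)^\alpha .$$
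It remains to show that $Z^\alpha=B^\alpha{}_{\beta(-1)}\partial\lambda^\beta-\lambda^\alpha_{(-1)}T_V$ is a multiple of $\partial^2\lambda^\alpha$.

Because $\lambda\gamma_m\partial\lambda=0$, the operator $\lambda^\gamma_{(0)}$ sends both $B^\alpha{}_{\beta(-1)}\partial\lambda^\beta$ and $\lambda^\alpha_{(-1)}T_V$ to $-\lambda^\alpha\partial\lambda^\gamma$. The operators $\lambda^\gamma_{(n)}$ with $n>0$ kill both. Hence $Z^\alpha$ commutes with $\mathcal O_X$, and is a differential polynomial on each chart.

Use a weight basis and the chart of §3.1 with $e=\lambda^\alpha$. The vector $Z^\alpha$ has the same Cartan weight as $e$. The element $2J-h$ acts by $0$ on $e$ and by $1$ on each $y_i$, so no $y_i$ occurs. Thus
$$Z^\alpha=c_1\partial^2e+c_2(\partial e)^2/e .$$
On a neighbouring chart $e$ is one of the ten unrestricted coordinates, so regularity forces $c_2=0$. By covariance $c_1$ is independent of $\alpha$. ∎

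## 5. The reduced complex

Every $k\neq0$ is conjugate under the complex Lorentz group to
$$k^+=1,\qquad k^i=0\quad(1\le i\le8),\qquad k^-=-t,\quad\text{where } t=k^2.$$
Here $P^2=P^iP^i-P^+P^-$. We identify the Fock spaces for different $t$.

Split spinors into $\mathrm{Spin}(8)$ halves, writing $\lambda=(\lambda',\lambda'')$ and likewise for $\theta$ and $p$, so that
$$P_m\gamma^m_{\alpha\beta}=\begin{pmatrix}P^-&P^i\gamma^i\\P^i\gamma^i&P^+\end{pmatrix},\qquad P_m\gamma^{m\,\alpha\beta}=\begin{pmatrix}-P^+&P^i\gamma^i\\P^i\gamma^i&-P^-\end{pmatrix}.$$

Let $M=V^{(j)}$ with $j\in\{0,1,2\}$. Define a *degree* on $C(M)$ by
$$\deg\lambda'=\deg\theta'=1,\qquad\deg p'=-1,\qquad\deg P^\pm_n=\pm2\quad(n\ne0),$$
with $\lambda'',\theta'',p'',P^i$ and $t$ of degree zero. On $M$, the degree is the zero mode of the Cartan element of $\mathfrak g_0$ that acts by $1$ on $\lambda'$ and by $0$ on $\lambda''$. Put
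$$\chi_n=p'_n+\tfrac12\sum_{m\ne0}P^-_m\theta'_{n-m},\qquad\psi_n=p''_n+\tfrac12\theta''_n,\qquad s_n=p''_n-\tfrac12\theta''_n .$$

By boost invariance, each quartic term of $Q$ has two primed factors. So the decomposition of $Q$ by degree is $Q=Q_0+Q_1+Q_2$, where
$$Q_0=\sum_n(\lambda'_{-n}\cdot\chi_n+\lambda''_{-n}\cdot\psi_n),\qquad Q_1=\tfrac12\oint P^i(\lambda'\gamma^i\theta''+\lambda''\gamma^i\theta'),$$
$$Q_2=-\tfrac t2\sum_n\lambda'_{-n}\cdot\theta'_n+(\text{terms independent of }t).\tag{5.1}$$
Both $Q_1$ and the unwritten terms in $Q_2$ vanish in energy zero.

The fields $\psi$ and $\sqrt{-1}\,s$ are mutually anticommuting systems of eight free periodic fermions. The modes $P^i_n$ and $s_n$ generate $\mathcal F$, and they do not occur in $Q_0$. Thus
$$(C(M),Q_0)=R(M)\otimes\mathcal F,\qquad R(M)=(M\otimes E,\,Q_0),$$
where $E$ is the Fock space of $p',\theta',\psi$ and the $P^\pm_n$ with $n\neq0$. We call $R(M)$ the *reduced complex*. It does not depend on $t$.

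Fix a primed spinor index $\alpha$ in an orthonormal basis, and suppress it. The supercharge $q=q_\alpha$ satisfies $q^2=t/2$. Its decomposition by degree is $q=q_{-1}+q_0+q_1$, with
$$q_{-1}=p'_0-\tfrac12\sum_{m\ne0}P^-_m\theta'_{-m},\qquad q_0=-\tfrac12\sum_nP^i_{-n}\gamma^i\theta''_n .$$
The operator $q_{-1}$ acts on $R(M)$ and anticommutes with $Q_0$.

We also need the operator $\mathcal G=\sum_{n\ne0}P^i_{-n}\gamma^is_n$ on $\mathcal F$. For fixed $\alpha$ the matrix $(\gamma^i_{\alpha b})_{i,b}$ is orthogonal. So $\mathcal G$ is a Dirac–Ramond operator, and
$$\mathcal G^2=-N\ \text{ on }\mathcal F_N,\qquad\mathcal G\mathcal F_0=0.\tag{5.2}$$

**Lemma 5.1.** *There is an odd operator $\zeta$ of ghost number zero on $R(M)\otimes\mathcal F_0$ with $\{Q_0,\zeta\}=0$ and $\{q_{-1},\zeta\}=N$.*

*Proof.* Set $t=0$. The terms of degree at most zero in $\Xi_{(1)}$ come from the first two terms of $\Xi$. They are
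$$-\tfrac12\oint P^-\theta'+\tfrac12\oint\big(p'+\tfrac12P^-\theta'+\tfrac12P^i\gamma^i\theta''\big)-\tfrac12\sum_nP^i_{-n}\gamma^i\psi_n=\tfrac12(q_{-1}+q_0-\mathcal G).$$
Hence
$$\Xi^\circ:=\Xi_{(1)}-\tfrac12q=-\tfrac12\mathcal G+\Xi_1+(\text{degree}\ge2),$$
with $\Xi_1$ of degree one.

By Lemma 4.1, $\{Q,\Xi^\circ\}=0$ and $\{q,\Xi^\circ\}=N$. The degree one part of the first identity and the degree zero part of the second are
$$\{Q_0,\Xi_1\}=\tfrac12\{Q_1,\mathcal G\},\qquad\{q_{-1},\Xi_1\}=N+\tfrac12\{q_0,\mathcal G\}.$$
The projection $\pi_0$ onto $R(M)\otimes\mathcal F_0$ commutes with $Q_0$ and $q_{-1}$, and $\pi_0\mathcal G=\mathcal G\pi_0=0$. So $\zeta=\pi_0\Xi_1\pi_0$ has the required properties. ∎

## 6. The vanishing theorem

The algebra $\widehat{\mathfrak{so}}_8$ acts on $M$ at level $-3$, on $(p',\theta')$ at level $2$, and on $\psi$ at level $1$. The diagonal action
$$\hat a_n=a_{(n)}+a_n^E$$
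on $R(M)$ therefore has level zero. It commutes with $Q_0$, because $\lambda'$ and $\chi$ transform in dual representations of the loop algebra, as do $\lambda''$ and $\psi$.

**Proposition 6.1.** *If $g\ne-4j$, then $\mathfrak{so}_8$ acts trivially on $H^g(R(V^{(j)}))$.*

*Proof.* Let $e\in\mathfrak{so}_8$ be a root vector, with triple $(e,h,f)$. Throughout this proof, modes $a_{(n)}$ refer to the original, unflowed action on $V$.

Since $\operatorname{ad}e_{(-1)}$ is nilpotent on $\hat{\mathfrak g}$, the Ore localization $V_e=V[e_{(-1)}^{-1}]$ is a smooth $\hat{\mathfrak g}$-module. It is graded by $\Delta_e=\Delta-\frac12h_{(0)}$. The operator $e_{(-1)}$ preserves $\Delta_e$, and no creation operator lowers it. Hence $\Delta_e\ge0$ on $V_e$.

*Step 1: all ghost number in $V_e$ is carried by four βγ pairs.*

Write $e(z)=e_{(-1)}(1+u(z))$. The modes of $e$ commute, and those with $n\ge0$ lower $\Delta_e$. So every formal power series in $u(z)$ defines a field on $V_e$. In particular $e(z)^{-1}$ exists, and $e^{-1}\partial e=\partial\log(1+u)$ has zero residue.

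The element $J$ lies in the centralizer $\mathfrak{sl}_6$ of the triple. The spaces $\mathfrak g^1\cap\mathfrak g_{1}$ and $\mathfrak g^1\cap\mathfrak g_{-1}$ are four-dimensional. Choose bases $y_r$ and $w^r$ of them with $[w^r,y_s]=\delta^r_se$.

The fields $J$, $y_r$ and $w^r$ commute with $e(z)$. Therefore $y_r(z)$ and $\beta^r(z)=e(z)^{-1}w^r(z)$ form a βγ-system:
$$[\beta^r_{(m)},y_{s(n)}]=\delta^r_s\delta_{m+n,-1}.$$
Their modes with $n\geq0$ lower $\Delta_e$. By the algebraic Stone–von Neumann theorem, $V_e=\mathcal W\otimes V'$, where $\mathcal W$ is the polynomial Fock module and $V'$ is the joint kernel of these modes.

The element $\phi(J)$ is a multiple of $\sum_r y_rw^r$. So (2.2) gives, for some constants $c_1,c_2$,
$$e(z)J(z)=c_1\sum_r{:}y_r(z)w^r(z){:}+c_2\,\partial e(z).$$
All terms commute with $e_{(-1)}$, so this identity holds on $V_e$. Multiply by $e(z)^{-1}$ and take the residue to obtain
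$$J_{(0)}=c_1\oint\sum_r{:}y_r\beta^r{:}\,.$$
Thus $J_{(0)}V'=0$.

*Step 2: the cohomology of $(V_e\otimes E,Q_0)$ lies in ghost number $-4j$.*

The terms of $Q_0$ change the $h^E_0$-weight by $-1$, $0$ or $1$. The part that changes it by $-1$ is
$$\delta=\sum_{r,n}y_{r(j-1-n)}\,c^r_n,$$
where the $c^r$ are the four components of $(\chi,\psi)$ of weight $-1$. Let $b_r$ be the dual components of $(\theta',\psi)$, of weight $1$. Then $\{c^r_m,b_{s,n}\}=\delta^r_s\delta_{m+n,0}$. For weight reasons, the $c$'s anticommute among themselves, and so do the $b$'s.

Fix $(r,n)$ and abbreviate $y=y_{r(j-1-n)}$, $\beta=\beta^r_{(n-j)}$, $b=b_{r,-n}$ and $c=c^r_n$. Then
$$\{\delta,\beta b\}=y\beta+bc .$$
Let $\nu\geq0$ be the occupation number of this bosonic mode in $\mathcal W$. The operator $y\beta$ equals $\nu$ if $y$ is a creation operator, and $-\nu-1$ otherwise. Since $bc$ is a projection, $y\beta+bc$ can vanish only where $\nu=0$.

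As $(r,n)$ varies, these null-homotopic operators are simultaneously diagonalizable. So $H(\delta)$ is a subquotient of $V'\otimes E$. By Step 1 and (2.1), it lies in ghost number $-4j$.

Now filter by $h^E_0+g$, for which $\delta$ is the leading differential. The complex is a direct sum of eigenspaces of $N-\frac12\hat h_0$. At fixed ghost number this operator is
$$\Delta_e+\big(N^E-\tfrac12h^E_0\big)+\text{constant},$$
where $N^E$ is the energy on $E$.

We have $\Delta_e\ge0$. Moreover, $E$ has only finitely many states with $N^E-\frac12h_0^E$ below a given bound, because its generators have $h$-weight at most $1$. The filtration is therefore finite in each ghost number of each summand. Its spectral sequence converges, which proves Step 2.

*Step 3: integrability.*

The same finiteness shows that $e^E_{-1}$ is locally nilpotent on $E$. Hence inverting $\hat e_{-1}=e_{(-1)}+e^E_{-1}$ is the same as inverting $e_{(-1)}$. Localization is exact and $\hat e_{-1}$ commutes with $Q_0$. By Step 2, $\hat e_{-1}$ is therefore locally nilpotent on $H=H^g(R(V^{(j)}))$ for $g\ne-4j$.

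The operators $\hat f_1$, $\hat e_0$ and $\hat f_0$ are also locally nilpotent, since energy is bounded below and the $(N,g)$-components are finite-dimensional. The level is zero, so $(\hat e_{-1},\hat h_0,\hat f_1)$ and $(\hat e_0,\hat h_0,\hat f_0)$ are $\mathfrak{sl}_2$-triples acting integrably on $H$.

Suppose $0\ne v\in H$ has $\hat h_0$-weight $m>0$ and energy $N$. Then $\hat e_0^{\,m}\hat f_1^{\,m}v$ is nonzero, of weight $m$ and energy $N-m$. Iterating contradicts $N\ge0$. So $\hat h_0$ acts by zero for every root, and $\mathfrak{so}_8$ acts trivially. ∎

**Corollary 6.2.** *If $g\ne-4j$, then $H^g(R(V^{(j)}))$ is concentrated in energy zero.*

*Proof.* As the primed index varies, the operators $q_{-1}$ span a nontrivial irreducible representation of $\mathfrak{so}_8$. By Proposition 6.1 they act by zero on $H^g(R(V^{(j)}))$. By Lemma 5.1, so does $N$. ∎

The energy zero part is the pure spinor superparticle. We need its cohomology together with the degree grading.

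**Lemma 6.3.** *The energy zero cohomology of $R(V)$ consists of two lines, with $(g,\deg)=(1,1)$ and $(2,3)$.*

*Proof.* In energy zero, $C(V)=A\otimes\Lambda[\theta]$ and $Q_0=\lambda\cdot\partial/\partial\theta+\frac12\lambda''\cdot\theta''$. Filter by the total polynomial degree $n$ in $\lambda$ and $\theta$. The first page is the Koszul homology of $A$, which is known from its minimal resolution [CR]:

| $(g,n)$ | $(0,0)$ | $(1,2)$ | $(1,3)$ | $(2,5)$ | $(2,6)$ | $(3,8)$ |
|---|---|---|---|---|---|---|
| $\mathfrak{so}_{10}$-module | $\mathbf 1$ | $\mathbf{10}$ | half-spin | half-spin | $\mathbf{10}$ | $\mathbf 1$ |
| degrees | $0$ | $0,1^8,2$ | $1^8,2^8$ | $2^8,3^8$ | $2,3^8,4$ | $4$ |

Exponents denote multiplicities. The last row follows because the degree is $n/2$ plus the boost weight.

The cohomology has the tensor factor $\mathcal F_0$, so each of its $(g,\deg)$-components has dimension divisible by $16$. In the table, only $(1,1)$ and $(2,3)$ have dimension as large as $16$, and each has exactly $16$. Both survive, since nothing else has degree $1$ or $3$. ∎

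## 7. Proof of Theorem A(1) and A(2)

Fix $N$, and regard the energy $N$ part of $C(V)$ as a complex over $\mathbb C[t]$. It has finite rank in each ghost number.

We first remove $Q_1$ by a field-dependent null rotation, an idea used in [BJ]. Let $\Lambda^i_n$ be the modes of the total Lorentz currents of the $(\lambda,p,\theta)$ system that satisfy
$$[\Lambda^i_m,\lambda''_n]=\gamma^i\lambda'_{m+n},\qquad[\Lambda^i_m,\theta''_n]=\gamma^i\theta'_{m+n},\qquad[\Lambda^i_m,p'_n]=-\gamma^ip''_{m+n}.$$
They commute with $\lambda'$, $\theta'$ and $p''$.

The operator $K=\sum_{n\ne0}P^i_{-n}\Lambda^i_n$ has degree one and preserves $N$ and $g$. So it is nilpotent in each ghost number. The formulas above give
$$[K,Q_0]=Q_1,\qquad q_0-[K,q_{-1}]=\mathcal G.$$
In the first identity only the term $\frac12\sum\lambda''_{-n}\cdot\theta''_n$ of $Q_0$ contributes. Therefore
$$\widetilde Q=e^{-K}Qe^K=Q_0+\widetilde Q_2+(\text{degree}\ge3),\qquad\widetilde Q_2=Q_2-\tfrac12[K,Q_1],$$
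$$\tilde q=e^{-K}qe^K=q_{-1}+\mathcal G+(\text{degree}\ge1).$$

Choose a contraction of $R(V)$ onto its cohomology, compatible with the gradings and with $\mathrm{Spin}(8)$, and tensor it with $\mathcal F$. Denote its inclusion and projection by $\iota$ and $\pi$. Let $\mathcal H^g$ be the energy $N$ part of $H^g(R(V))\otimes\mathcal F$.

By Corollary 6.2 and Lemma 6.3, $\mathcal H^g=0$ for $g\notin\{0,1,2\}$. Also $\mathcal H^1\cong\mathcal F_N$ lies entirely in degree $1$, and $\mathcal H^2\cong\mathcal F_N$ lies entirely in degree $3$.

The homological perturbation lemma gives a $\mathbb C[t]$-linear homotopy equivalence from the complex with differential $\widetilde Q$ to a complex
$$\mathcal H^0[t]\xrightarrow{D^0}\mathcal H^1[t]\xrightarrow{D^1}\mathcal H^2[t].$$
The perturbation series are finite in each ghost number. Specializing $t$ proves A(1).

Since $\widetilde Q-Q_0$ has degree at least two, $\iota$ and $\pi$ are corrected only in degree at least two. Comparing degrees gives $D^1=\pi\widetilde Q_2\iota$. In (5.1), the coefficient of $t$ acts on $R(V)$ alone. Hence
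$$D^1=\kappa t+\Phi_N,$$
where $\Phi_N\in\operatorname{End}\mathcal F_N$ is independent of $t$, the scalar $\kappa$ is independent of $N$, and $\Phi_0=0$.

We determine $D^1$ by supersymmetry. The chain map induced by $\tilde q$ is $\pi(q_{-1}+\mathcal G)\iota$ plus terms of positive degree. Because $\mathcal H^2$ lies in a single degree, this map equals $\pm\mathcal G$ on $\mathcal H^2[t]$. Its square is $-N$ by (5.2). On cohomology its square is also $q^2=t/2$. Thus
$$(t+2N)\operatorname{coker}D^1=0.$$

Taking $N=0$ shows that $\kappa\ne0$. For general $N$ it follows that $\operatorname{coker}D^1\cong\mathcal F_N$, with $t$ acting by $-\Phi_N/\kappa$. So $\Phi_N=2N\kappa$, and
$$D^1=\kappa\,(t+2N).$$
This map is injective over $\mathbb C[t]$, so $D^1D^0=0$ forces $D^0=0$. Setting $t=k^2$ proves A(2). ∎

## 8. Proof of Theorem B and Theorem A(3)

On the chart $\{\lambda^\alpha\ne0\}$, and on its intersections with other charts, $\theta_0^\alpha(\lambda_0^\alpha)^{-1}$ is a contracting homotopy for both $Q$ and $Q_0$. Hence the full total complex $C(\check C)$ is acyclic for either differential.

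We claim that
$$H^g(C(V^{(1)}))=0\ \text{ for }g\ne-4,\qquad H^g(C(V^{(2)}))=0\ \text{ for }g\le-11.\tag{8.1}$$
The degree filtration is finite in each $(N,g)$-component. So it suffices to prove these statements with $R$ in place of $C$.

The first follows from Corollary 6.2, because $V^{(1)}$ has no states of energy zero.

For the second, Corollary 6.2 reduces us to energy zero. There $\check C$ has cohomology only in degrees $0$ and $10$. Acyclicity for $Q_0$ then gives, in energy zero,
$$H^g(R(V^{(2)}))\otimes\mathcal F_0\cong H^{g+11}(R(V))\otimes\mathcal F_0 .$$
The right side vanishes for $g\le-11$ by Lemma 6.3. This proves (8.1).

Write $\mathbb H^n=H^n(C(\tau_{\le3}\check C))$. By acyclicity,
$$\mathbb H^n\cong H^{n-1}\big(C(\check C/\tau_{\le3}\check C)\big).$$
By Theorem C, the right side is an extension of subquotients of $H^{n-8}(C(V^{(1)}))$ and $H^{n-11}(C(V^{(2)}))$. So (8.1) gives $\mathbb H^n=0$ for $n\le0$.

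Theorem C also gives the long exact sequence
$$\cdots\to H^{n-4}(C(V^{(1)}))\to H^n(C(V))\to\mathbb H^n\to H^{n-3}(C(V^{(1)}))\to\cdots .$$
By (8.1), $\mathbb H^n\cong H^n(C(V))$ for $n\ge1$. Together with A(1) and A(2), this proves Theorem B.

Since $\mathbb H^{-1}=\mathbb H^0=0$, the same sequence gives
$$H^0(C(V))\cong H^{-4}(C(V^{(1)})).$$
The complex $C(V^{(1)})$ is finite-dimensional in each energy and has cohomology only in ghost number $-4$. Its Euler characteristic therefore gives
$$\sum_N\dim H^0_N\,x^N=2^{16}x^2\prod_{n\ge1}\frac{(1+x^n)^{32}}{(1-x^n)^{10}}\ \operatorname{tr}_V\!\big((-1)^{J_{(0)}}x^{\Delta}\big).\tag{8.2}$$
The trace begins $1+(46-32)x+\cdots$, so the series begins $2^{16}(x^2+56x^3+\cdots)$. This proves A(3). ∎
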